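\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cC}{\mathcal C}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fQ}{\mathfrak Q}
\newcommand{\fY}{\mathfrak Y}
\newcommand{\fH}{\mathfrak H}
\newcommand{\fK}{\mathfrak K}
\newcommand{\fL}{\mathfrak L}
\newcommand{\Ovir}{\cO^{\mathrm{vir}}}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Mod}{Mod}

\title{The WDVV-equation in quantum K-theory\\ of positive and mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

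{\bf 0. Introduction.}
The invariants of quantum K-theory are Euler characteristics of coherent
sheaves, and hence integers. One expects such numbers to make sense for a
variety over any field, and to stay unchanged when the variety is reduced modulo
a prime. We show that in genus $0$ this is so, and that the resulting invariants
satisfy the Witten--Dijkgraaf--Verlinde--Verlinde equation.

The K-theoretic form of this equation was found by Givental \cite{G} for complex
homogeneous spaces. Lee \cite{L} extended it to complex projective manifolds,
Mann and Robalo \cite{MR} recovered it from derived geometry, and Abouzaid,
McLean and Smith \cite{AMS} treated closed symplectic manifolds. The last paper
and the recent work of Bouaziz, Huq-Kuruvilla and Lee \cite{BHL} also cover other
cohomology theories. All of this takes place in characteristic zero.

In characteristic $p$ the stacks $X_{n,d}$ of stable maps are still proper
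\cite{AO}, and Poma \cite{P} has studied their cohomological invariants.
K-theory meets a further obstacle. A stable map with $p$ identical branches may
have $\ZZ/p$ in its automorphism group, and a branch mapped by Frobenius may
contribute $\alpha_p$. These groups have cohomology in all degrees, so nothing
forces the alternating sum defining the Euler characteristic to be finite. Such
maps exist already for $X=\PP^1$, in every degree $d\geq p$.

Our result, formulated precisely in Section 7, is the following.
{\em Every smooth projective scheme $X$ over a regular noetherian ring of finite
dimension has integral K-theoretic Gromov--Witten classes of genus $0$ in all
degrees. They satisfy the WDVV-equation and the string equation, and commute with
change of the base ring. Over a field whose characteristic is zero, or exceeds
the degree, they are the classes of Givental and Lee.}
The ring may be any field, any discrete valuation ring, or $\ZZ$. We do not assume
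that $X$ lifts to characteristic zero.

We replace the rational tails of stable maps by flat limits of graphs, which have
no automorphisms. This changes the invariants, and we compensate by adding
unordered points to the curve. The comparison with stable maps rests on a
uniqueness theorem for K-classes on the stack of all quasimaps (Proposition 3).

Several ingredients are borrowed. Quasimaps come from \cite{MOP,CKM}. The
correction by the polynomial part of a $J$-function is modelled on the mirror map
of quasimap wall-crossing \cite{CK,TY,ZZ}, and the unordered points on Givental's
permutation-equivariant inputs \cite{G2}. Those wall-crossing theorems use a
perfect obstruction theory on quasimaps, which is not available for a general
$X\subset\PP^N$. Our uniqueness proof is instead of the type introduced by Atiyah
and Bott \cite{AB} for equivariantly perfect stratifications. The
inclusion--exclusion argument of Section 5 is Givental's.

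\medskip

{\bf 1. Correlators.}
Let $S$ be the spectrum of a regular noetherian ring of finite dimension, and let
$X$ be smooth and projective over $S$. Products are taken over $S$. Fix line
bundles $P_1,\dots,P_r$ on $X$, some tensor monomial $\cO(1)$ in which embeds $X$
into $\PP^N_S$, $N\geq1$. The {\em degree} of a curve in a geometric fiber of $X$
is the vector $d\in\ZZ^r$ of the degrees of the $P_i$, and $|d|$ is the degree of
$\cO(1)$. Series in $Q^d$ range over the monoid generated by the degrees of
curves. It has finitely many elements with a given $|d|$.

For a locally noetherian algebraic stack $Y$, let $K_\circ(Y)$ be the inverse
limit of the Grothendieck groups of coherent sheaves on its quasi-compact open
substacks. For $Y=X^n$ this is the ring $K(X^n)$ of vector bundles. We use the
following standard facts (see \cite{Kh,AOV}).

On a noetherian stack, a class which vanishes on an open substack is pushed
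forward from the closed complement, and pull-back to a vector bundle is an
isomorphism. For $Y\to M\leftarrow Y'$ with $M$ regular there is a product
\[ [F]\cdot_M[F']=\sum(-1)^i[\operatorname{Tor}_i^{\cO_M}(F,F')]
   \in K_\circ(Y\times_MY'). \]
For $g:M'\to M$ we write $g^!a=a\cdot_M[\cO_{M'}]$. Call a morphism {\em tame} if
its relative stabilizers are finite and linearly reductive. Proper tame morphisms
have push-forwards in $K_\circ$, and these commute with the products.

If $\pi:C\to Y$ is a flat proper family of curves, then the derived stack of maps
$f$ from its fibers to $X$ is algebraic \cite{HP}. It is quasi-smooth over $Y$,
with tangent complex $R\pi_*f^*T_X$. It therefore defines a class
$\Ovir=\sum(-1)^i[\pi_i\cO]$ on the underlying classical stack. By the Tor
spectral sequence, derived fiber products over a regular $M$ correspond to the
products $\cdot_M$ of these classes. In characteristic zero, the Gromov--Witten
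classes of Givental and Lee are $\ev_*\Ovir_{X_{n,d}}\in K(X^n)$; see \cite{MR}.

We will construct symmetric classes $\Omega_{n,d}\in K(X^n)$ for $n\geq2$, where
by convention $\Omega_{2,0}=[\cO_\Delta]$. Over a field they define the
{\em correlators}
\[ (\phi_1,\dots,\phi_n)_{n,d}
 =\chi\bigl(X^n;\Omega_{n,d}\otimes(\phi_1\boxtimes\dots\boxtimes\phi_n)\bigr)
 \in\ZZ. \]
Since $K(X^n)$ need not obey the K\"unneth formula, we work with kernels, as in
\cite{MR,BHL}. Take finitely many $\phi_\alpha\in K(X)$, put
$t=\sum t_\alpha\phi_\alpha$, and let
\[ G_k=\sum_{n\geq0}\sum_d\frac{Q^d}{n!}\,
  \pr_*\bigl(\Omega_{k+n,d}\otimes(1^{\boxtimes k}\boxtimes t^{\boxtimes n})\bigr),
  \qquad k=2,3, \]
where $\pr:X^{k+n}\to X^k$ is the projection. We read $G_k$ as a series in $Q$ and
in the divided powers of the $t_\alpha$, with coefficients in $K(X^k)$, so that no
denominators occur. The sign $\circ$ denotes convolution of the last factor of
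one kernel with the first factor of the next. The constant term of $G_2$ is the
identity kernel $[\cO_\Delta]$, so $G_2$ has an inverse.

\medskip

{\bf 2. Quasimaps, modifications and gluing.}
Let $\fM_n$ be the smooth stack of prestable genus $0$ curves with $n$ markings.
Nodes and markings are called special points. A {\em quasimap} on a family $C$ of
such curves is a line bundle $L$ with sections $u=(u_0,\dots,u_N)$, subject to two
conditions. The common zeros, called {\em base points}, are finite in number on
each fiber and avoid the special points. The map to $\PP^N$ defined away from
them lands in $X$. The {\em length} of a base point is the order of vanishing of
$u$.

Quasimaps form an algebraic stack $\fQ_n$, representable and of finite type over
$\fM_n$ for each value of $\deg L$. The markings give evaluation maps to $X$.
Forgetting them, without contracting anything, is a smooth map $\fQ_n\to\fQ_0$.
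The base change of $\fQ_{n'+n''}$ along the gluing map
$\fM_{n'+1}\times\fM_{n''+1}\to\fM_{n'+n''}$ is $\fQ_{n'+1}\times_X\fQ_{n''+1}$.

A {\em modification} of a family $C/T$ in $\fM_n$ is a $T$-morphism
$\rho:C'\to C$ with the following properties. The space $C'$ is flat, proper and
finitely presented over $T$, with fibers of dimension $1$. The map $\rho$ is an
isomorphism outside a closed subset of $C$ which is finite over $T$ and avoids the
special points. The least such subset is the {\em center}. By flatness its
formation commutes with base change. The fibers of $C'$ may be non-reduced.

The stack of all proper curves is algebraic and locally of finite type over $\ZZ$
\cite{dJHS}. Hence so is the stack $\Mod_n$ of modifications. The trivial
modifications form an open copy of $\fM_n$ in it. Let $\fY_n$ be the
scheme-theoretic closure of this copy. {\em We take the closure over $\ZZ$, and
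only then change the base to $S$.}

\medskip

{\bf Lemma 1.} {\em
(a) The stack $\fY_n$ is flat over $\fM_n$. If $T\to\fM_n$ is a morphism with $T$
flat and locally of finite type over $\ZZ$, then $\fY_n\times_{\fM_n}T$ is the
closure of the trivial locus in $\Mod_n\times_{\fM_n}T$.

(b) The base change of $\fY_{n'+n''}$ along the gluing map is
$\fY_{n'+1}\times\fY_{n''+1}$.

(c) At a geometric point of $\fY_n$, each point of the center contributes zero to
$\chi(\cO_{C'})-\chi(\cO_C)$.

(d) The modifications with $C'$ prestable of genus $0$ form an open substack of
$\fY_n$. It is \'etale over $\fM_n$ by $\rho\mapsto C'$.}

\medskip

{\em Proof.} We work over $\ZZ$. Let $\Mod(\PP^1)$ be the stack of modifications
of the fixed curve $\PP^1$, and let $\fY(\PP^1)$ be the closure of its trivial
locus. This closure is flat over $\ZZ$, and $\chi(\cO_{C'})=1$ on it.

Consider a geometric point of $\Mod_n$ with center $x_1,\dots,x_m$. Over a suitable
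smooth chart $T_0$ of $\fM_n$, each $x_i$ has an open neighborhood $U_i\subset C$,
free of special points, which is also open in $\PP^1_{T_0}$. To find it, use the
map to $\PP^1$ defined by $\cO(s)$, where $s$ is a section through the component
of $x_i$. Let $W\subset T_0\times\Mod(\PP^1)^m$ be the open substack where the
$i$-th center lies in $U_i$ and the centers are disjoint in $C$. Zariski gluing
gives a map $W\to\Mod_n\times_{\fM_n}T_0$ whose image contains our point. It is
\'etale: a nilpotent thickening does not change the center as a set, so a
deformation of a glued modification splits uniquely into its $m$ pieces.

Closure commutes with flat base change. Applying this to one factor at a time, we
see that for $T$ flat over $\ZZ$ the closure of the trivial locus in
$T\times\Mod(\PP^1)^m$ is $T\times\fY(\PP^1)^m$. This proves (a) and (c). A
modification of a glued curve is a pair of modifications of its halves, so (b)
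follows from (a) in the same way.

In (d) we have $R\rho_*\cO_{C'}=\cO_C$. So an infinitesimal deformation of $C'$
induces a unique deformation of $(C,\rho)$, in which $\cO_C=\rho_*\cO_{C'}$. Thus
these modifications form an open substack of $\Mod_n$ which is \'etale over
$\fM_n$. It is reduced, and the locus where $C'$ is smooth, on which $\rho$ is
trivial, is dense in it. Hence it lies in $\fY_n$. $\square$

\medskip

{\bf Lemma 2.} {\em Let $\rho:C'\to C$ be a modification, and let $L'$ be a line
bundle on $C'$ with sections $u'_0,\dots,u'_N$ having no common zero over the
special points. Suppose that on each geometric fiber a general linear combination
of them is not a zero divisor. Then
\[ L=\det R\rho_*L'\otimes(\det R\rho_*\cO_{C'})^{-1} \]
equals $L'$ away from the center, and the $u'_i$ extend uniquely to sections $u_i$
of $L$. On a geometric fiber, the divisor of a general combination of the $u_i$
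is the direct image of the zero-cycle of the same combination of the $u'_i$.}

\medskip

{\em Proof.} The two complexes are perfect, since $C'$ is flat over the base and
$C$ is smooth near the center. Extensions are unique because the complement of
the center is schematically dense. So we may work smooth-locally on the base and
replace the $u'_i$ by general combinations. The cokernel $F$ of
$u'_i:\cO_{C'}\to L'$ is then finite and flat over the base, and lies over the
smooth locus of $C$. Therefore $\rho_*F$ has locally a two-term free resolution.
The determinant of this resolution is the required section of $\det\rho_*F=L$
\cite{KM}. Its order at a point of a fiber is the length of $\rho_*F$ there.
$\square$

\medskip

Consider now the derived stack of maps $f:C'\to X$, where $\rho:C'\to C$ varies in
$\fY_n$. It has two open substacks:
\begin{itemize}
\item $\fH_n$, where $(\rho,f):C'\to C\times X$ is a closed embedding;
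\item $\fK_n$, where $C'$ is prestable of genus $0$ and $(\rho,f)$ is a stable map.
\end{itemize}
We use the same letters for the underlying classical stacks, which carry the
classes $\Ovir$. Lemma 2 with $L'=f^*\cO(1)$ maps both to $\fQ_n$, preserving
$|d|$. Denote either map by $\kappa$.

We use the theorem of Abramovich and Oort \cite{AO} that stable maps of given genus
and degree to a projective scheme over a noetherian base form a proper stack with
finite stabilizers.

\medskip

{\bf Lemma 3.} {\em At a geometric point of $\fH_n$ or $\fK_n$, the center of
$\rho$ is the set of base points of the associated quasimap. Both maps $\kappa$ are
proper, and the first is representable.}

\medskip

{\em Proof.} Base points clearly lie in the center. If $\rho^{-1}(x)$ contains a
curve, then it contains one which $f$ does not contract, and $x$ is a base point by
Lemma 2. If $\rho^{-1}(x)$ is finite, then $\rho$ is an isomorphism near $x$. This is
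clear when $C'$ is prestable. When $C'\subset C\times X$, it is near $x$ the graph of
a map together with possible embedded or isolated points, and Lemma 1(c) excludes
those.

In a fixed degree, $\fH_n$ is locally closed in the relative Hilbert scheme of
$C\times X$ over $\fM_n$. The Hilbert polynomial is fixed because
$\chi(\cO_{C'})=1$. Similarly $\fK_n$ is open in the relative stack of stable maps
to $C\times X$. So both maps $\kappa$ are separated and of finite type, and the
first is representable.

Take a quasimap over a discrete valuation ring, with base locus $B\subset C$ and
associated map $\varphi:C\setminus B\to X$, and a lift of its generic fiber. We must
extend the lift, possibly after extending the ring.

For $\fH_n$, take the flat closure $C'\subset C\times X$. Over $C\setminus B$ it is
the graph of $\varphi$. It is thus a modification, and it lies in the closed
substack $\fY_n$.

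For $\fK_n$, take the stable limit $(\rho,f)$. By continuity $f=\varphi\circ\rho$
over $C\setminus B$. A maximal subtree contracted by $\rho$ to a point outside $B$
would therefore be contracted in $C\times X$. It would meet the rest of $C'$ in at
most two points, which contradicts stability. The two branches over a node of $C$
meet, since $C'$ is connected. Hence $\rho$ is an isomorphism outside $B$.

In both cases the quasimap of the limit agrees with the given one outside finitely
many smooth points of the closed fiber. These are regular points of codimension
$2$, so the two agree everywhere. $\square$

\medskip

For $n\geq2$, let $\cQ_n\subset\fQ_n$ be the open substack of {\em stable}
quasimaps. This means that each component has at least two special points, and at
least three if $L$ has degree $0$ on it.

\medskip

{\bf Lemma 4.} {\em In each degree, $\cQ_n$ is proper and tame over $S$. Its
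preimage in $\fK_n$ is the derived stack $\coprod_dX_{n,d}$ of stable maps.}

\medskip

{\em Proof.} By Lemma 1(d) the preimage is \'etale over $\coprod X_{n,d}$. The map is
bijective on geometric points and their automorphisms, the inverse being the
contraction of all unmarked tails. So it is an isomorphism.

For $X=\PP^N$ the map $\kappa$ is surjective, because a base point of length $e$ is
produced by a tail covering a line $e$ times. The target of a proper surjection
from a proper stack is separated and universally closed. This proves properness
for $\PP^N$, and the stack for $X$ is closed in that for $\PP^N$.

Every end component of a stable quasimap carries a marking. So the automorphisms
of the marked curve fix all components and special points, and form a torus. The
automorphism group of the quasimap is a finite subgroup scheme of this torus, and
is therefore linearly reductive. $\square$

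\medskip

{\bf 3. Construction of the classes.}
We look for a series $A=\sum Q^dA_d$, where $A_d$ is a class in $K_\circ$ of the
part of $\fQ_0$ with $\deg L=|d|$. We keep the letter $A$ for its pull-backs by
smooth maps. Some notation is needed to state the conditions on $A$.

Let $Z=\coprod Z_e$ be the scheme of quasimaps on the fixed marked curve
$(\PP^1,\infty)$, with $e=\deg L$. Rotation of $\PP^1$ gives an action of $\Gm$, and
$[Z/\Gm]\to\fQ_1$ is smooth. Let $q$ be the character of the coordinate $z$. Writing
$u=u^{(0)}z^e+\dots+u^{(e)}$ with $[u^{(0)}]\in X$, we embed $Z_e$ into a vector
bundle over $X$ whose linear coordinates have characters $q,\dots,q^e$. Push-forward
to $X$, taken weight by weight, therefore defines a map
\[ \ch_q:K_\circ([Z_e/\Gm])\to K(X)((q)). \]
By homotopy invariance, each of its values is a Laurent polynomial divided by
$\prod_{j=1}^e(1-q^j\cO(-1))^{N+1}$. Put $J_d=(1-q)\ch_q(A_d)$.

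A {\em proper fraction} is a series $a/b$, where $a,b\in K(X)[q]$, $\deg a<\deg b$,
and the constant and leading coefficients of $b$ are units. Proper fractions form
a group which contains no non-zero Laurent polynomial. Division with remainder
writes $J_d$ uniquely as the sum of a Laurent polynomial and a proper fraction.

Let $\Sigma_m$ be the symmetric group, and let $\Gamma_m=(\Gm)^m\rtimes\Sigma_m$ act
on $\fM_m$ through $\Sigma_m$. Attach to each marking a copy of $\PP^1$ by its point
$\infty$, and move the marking to the point $0$. This defines
\[ b_m:[\fM_m/\Gamma_m]\to[\fM_m/\Sigma_m]. \]
Let $g_m:[\fM_m/\Gamma_m]\to\fM_0$ be $b_m$ followed by forgetting the markings.
The base change of $\fQ_0$ along $g_m$ is $[\fQ_m\times_{X^m}Z^m/\Gamma_m]$.

Over a field, the $m$-th external power of a $\ZZ/2$-graded sheaf on $[Z/\Gm]$ is a
sheaf on $[Z^m/\Gamma_m]$, with $\Sigma_m$ acting by the rule of signs. Its class
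depends only on the class of the sheaf. Indeed, an exact sequence induces an
equivariant filtration of the power, and powers of acyclic complexes are acyclic.
This defines $A^{\boxtimes m}$ as an equivariant class, graded by total degree.

The conditions are:
\begin{itemize}
\item[(A1)] On the open substack of quasimaps without base points, $A_d$ is the
class $\Ovir$ of maps of degree $d$.
\item[(A2)] For the gluing map $g:\fM_1\times\fM_1\to\fM_0$, we have
$g^!A=A\cdot_XA$.
\item[(A3)] If the base ring is a field, then
$g_m^!A=A\cdot_{X^m}A^{\boxtimes m}$, equivariantly under $\Gamma_m$.
\item[(A4)] For $d\neq0$, the series $J_d$ is a proper fraction.
\end{itemize}
By smooth pull-back and iteration, (A2) extends to curves with more markings and
to gluing at several nodes.

\medskip

{\bf Proposition 1.} {\em There is a canonical series $A$ satisfying (A1)--(A4).
It commutes with change of the base $S$.}

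\medskip

{\em Proof.} We first construct a series $A^\tau$ for every
$\tau=\sum_{d\neq0}Q^d\tau_d$ with $\tau_d\in K(X)[q^{\pm1}]$. Write
$\tau_d=\sum_a([V^+_{d,a}]-[V^-_{d,a}])q^a$ with vector bundles $V^\pm_{d,a}$. Over
$\fH_0$, let $C''\subset C'$ be the preimage of the smooth locus of $C$. It carries the
bundles
\[ V_d^\pm=\bigoplus_af^*V^\pm_{d,a}\otimes\rho^*\omega_C^{\otimes a}. \]
The relative symmetric powers $\Sym^jC''$ are flat over $\fH_0$ and commute with base
change \cite{D}. On $\Sym^jC''$ define a $\ZZ/2$-graded coherent sheaf $\mathcal V_d^j$
as follows. Over an affine chart of $\fH_0$ and for an affine open $U\subset C''$, its
sections on $\Sym^jU$ are
\[ \bigoplus_i\Sym^{j-i}V_d^+(U)\otimes\Lambda^iV_d^-(U). \]
The powers are taken over the ring of the chart, and the $i$-th term has parity $i$.
This is a module over the symmetric tensors in $\cO(U)^{\otimes j}$. It is flat over
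the chart and commutes with base change.

Let $\fH^\tau$ be the disjoint union of the fiber products $\prod_d\Sym^{j_d}C''$ over
$\fH_0$, for all finitely supported $(j_d)$. We regard a point of it as a map $f$ with
$j_d$ unordered {\em light points} of type $d$, and give it the degree
$\deg f+\sum j_dd$. The light points of type $d$ project to a relative Cartier divisor
$D_d$ on $C$ \cite{D}. Multiplying the quasimap of $f$ by the equation of
$\sum|d|D_d$, we obtain a representable map $\kappa:\fH^\tau\to\fQ_0$. It is proper by
the proof of Lemma 3: the light points of the generic fiber lie over $B$, so their
limits do too, and remain in $C''$. By flatness we may put
\[ A^\tau=\kappa_*\Bigl(Q^{\deg}\,\Ovir\otimes\bigotimes_d\mathcal V_d^{j_d}\Bigr). \]

This series depends only on $\tau$. For a direct sum of two graded bundles, the sheaf
$\mathcal V^j$ is the sum of the push-forwards of external products along the maps
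$\Sym^i\times\Sym^{j-i}\to\Sym^j$. An exact sequence of bundles gives a filtration
with the same graded pieces. If $V^+=V^-$ and $j>0$, the Koszul complex is exact, so
the contribution vanishes.

Condition (A1) holds because $\kappa$ is an isomorphism over quasimaps without base
points, by Lemma 3.

For (A2), a map from a glued curve is a pair of maps which agree at the node. So, by
Lemma 1(a) and (b), the derived base change of $\fH_0$ along $g$ is the derived product
$\fH_1\times_X\fH_1$. Over it, $C''$ is the disjoint union of two parts. Accordingly
$\Sym^jC''$ splits into products, and $\mathcal V_d^j$ into graded external products.
The map $\kappa$ is local on $C$, and thus respects these splittings. This proves (A2).
The same identifications hold when $m$ tails are attached. They are canonical, hence
$\Gamma_m$-equivariant, and the K\"unneth isomorphisms obey the rule of signs. This
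proves (A3).

It remains to choose $\tau$. The part of $\fH^\tau$ of degree $d$ over $Z$ contains a
copy of $X\times\Aff^1$, formed by the constant maps with one light point of type $d$.
It contributes $\tau_d/(1-q)$ to $\ch_q(A^\tau_d)$. The other parts involve only the
$\tau_{d'}$ with $|d'|<|d|$. Thus
\[ J_d=\tau_d+(\text{terms determined by the $\tau_{d'}$ with $|d'|<|d|$}), \]
and exactly one $\tau$ makes (A4) true. Let $A=A^\tau$ for this $\tau$.

The stack $\fY_0$ is flat over $\ZZ$. Derived mapping stacks, the sheaves
$\mathcal V_d^j$, push-forwards and division with remainder all commute with base
change. By induction on $|d|$, so do $\tau$ and $A$. $\square$

\medskip

Using Lemma 4, we define for $(n,d)\neq(2,0)$
\[ \Omega_{n,d}:=\ev_*\bigl(A_d|_{\cQ_n}\bigr)\in K(X^n). \]
These classes are symmetric, because $A$ is pulled back from $\fQ_0$. Both
$\Omega_{n,d}$ and $J_d$ are computed by push-forward from open parts of smooth
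pull-backs of $\fH^\tau$ whose description does not involve $\cO(1)$. So they do not
depend on the projective embedding.

\medskip

{\bf 4. Comparison with stable maps.}
We begin with two lemmas which hold over any $S$.

Let $E\to\fM_m$ be the sum of the tangent lines at the markings $x_i$, with
tautological sections $w_i$. Pull the universal curve back to $E$, blow it up along
$x_i\cap\{w_i=0\}$ for all $i$, and mark the proper transforms of the $x_i$. With
$(\Gm)^m$ scaling the lines, this gives a map
\[ h:[E/\Gamma_m]\to[\fM_m/\Sigma_m]. \]
On the zero section $h$ is $b_m$. On the open part where all $w_i\neq0$, it is the
identity of $[\fM_m/\Sigma_m]$.

Let $V\subset\fQ_m$ be the open substack defined by fixing $\deg L$ and, possibly, an
upper bound for the lengths of the base points. In the base changes of $V$ along $b_m$
and $h$, consider the open parts where the new components have degree $0$. They are
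$[V/\Gamma_m]$ and the vector bundle $[E|_V/\Gamma_m]$ over it. For
$\gamma\in K_\circ([V/\Sigma_m])$, let $\gamma_0$ be the restriction of $b_m^!\gamma$ to
$[V/\Gamma_m]$.

\medskip

{\bf Lemma 5.} {\em On $[E|_V/\Gamma_m]$, the class $h^!\gamma$ is the pull-back of
$\gamma_0$. In particular, $\gamma_0=0$ implies $\gamma=0$.}

\medskip

{\em Proof.} By homotopy invariance, a class on a vector bundle is the pull-back of
its restriction to the zero section. For the second claim, restrict to the part where
all $w_i\neq0$. $\square$

\medskip

{\bf Lemma 6.} {\em Let $\ev:Y\to X$ be proper and tame, let $a\in K_\circ(Y)$, and let
$\ell$ be a line bundle on $Y$. Then $\ev_*\bigl(a/(1-q\ell)\bigr)$ is a proper
fraction.}

\medskip

{\em Proof.} Some power $\ell^s$ descends to the coarse space. It is generically
trivial on each integral closed substack, so $\ell^s-1$ lowers the dimension of supports
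and acts nilpotently. The expansion
\[ \frac1{1-q\ell}=\bigl(1+q\ell+\dots+(q\ell)^{s-1}\bigr)
   \sum_{j\geq0}\frac{q^{sj}(\ell^s-1)^j}{(1-q^s)^{j+1}} \]
is therefore finite, and each term gives a proper fraction. $\square$

\medskip

For the rest of this section, the base is a field of characteristic $0$ or $p>D$, and
we consider only degrees with $|d|\leq D$.

\medskip

{\bf Proposition 2.} {\em The map $\kappa:\fK_0\to\fQ_0$ is tame, and the series
$\kappa_*(Q^{\deg}\Ovir)$ satisfies (A1)--(A4).}

\medskip

{\em Proof.} A relative stabilizer is a product of automorphism groups of one-pointed
stable maps with $|d|\leq D$. If $p>D$, the non-constant components are mapped
separably, so these groups are reduced. An automorphism of order $p$ cannot permute
branches, since each branch has positive degree. So it fixes all components and nodes.
It is then trivial on the contracted components by stability, and on the others because
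their degrees are less than $p$. This proves tameness.

Conditions (A1)--(A3) follow as in Proposition 1. For (A4) we recall the computation of
the $J$-function (cf.\ \cite{GL}). Let $d\neq0$, and consider the part of $\fK_1$ of degree
$d$ over $Z$. Modulo translations, a parametrization of the marked component amounts to
a non-zero tangent vector at the marking. Stabilizing $f$ sends this vector to zero
exactly when the marked component is contracted. The inverse operation is the blow-up
defining $h$. So the quotient by translations is the total space of $\ell^{-1}$ over
$X_{1,d}$, where $\ell$ is the cotangent line at the marking. Contracting a constant
rational component does not change $R\pi_*f^*T_X$, so the derived structure is pulled
back from $X_{1,d}$.

Functions on the total space contribute $1/(1-q\ell)$. Functions on the torsor of
translations, filtered by degree, contribute $1/(1-q)$. Hence
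$J_d=\ev_*\bigl(\Ovir_{X_{1,d}}/(1-q\ell)\bigr)$, and Lemma 6 applies. $\square$

\medskip

{\bf Proposition 3.} {\em Two series $A$ and $A'$ satisfying (A1)--(A4) coincide in
all degrees with $|d|\leq D$.}

\medskip

{\em Proof.} We use induction on $|d|$; the case $d=0$ is (A1). Put $\delta=A_d-A'_d$.
Among the quasimaps with $\deg L=|d|$, let $U_{e,m}$ consist of those whose base points
have length at most $e$, with at most $m$ of length exactly $e$. By semicontinuity these
are open substacks of $\fQ_0$. They increase in the lexicographic order, and
$U_{e+1,0}=U_{e,|d|}$. By (A1), $\delta$ vanishes on $U_{1,0}$. Assume that it vanishes on
$U_{e,m-1}$, where $m\geq1$ and $me\leq|d|$. We show that it vanishes on $U_{e,m}$.

{\em The closed stratum.} Let $V\subset\fQ_m$ consist of the quasimaps of degree $|d|-me$
whose base points have length less than $e$. Multiplying $u$ by the equation of
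$e(x_1+\dots+x_m)$ gives a map
\[ \iota:[V/\Sigma_m]\to U_{e,m} \]
with image $U_{e,m}\setminus U_{e,m-1}$. It is proper, because inside $U_{e,m}$ a base
point of length $e$ cannot absorb further length in a limit. It is injective on
geometric points and bijective on their automorphisms. It is unramified, because near
$x_i$ the zero scheme of the new sections is $e\,x_i$, and $e$ is invertible. So $\iota$ is
a closed embedding, and $\delta=\iota_*\gamma$ on $U_{e,m}$ for some
$\gamma$.\footnote{Strictly speaking, $\gamma$ exists on each quasi-compact open substack.
To prove that $\delta$ vanishes on a given one, we choose $\gamma$ on a larger one, which
also contains the curves obtained from the first by $b_m$ and $h$, with all tails of
degree $e$. The same convention applies in Section 6.}

{\em Restriction to curves with tails.} The stack $Y=[V\times_{X^m}Z_e^m/\Gamma_m]$ is open
in the base change of $\fQ_0$ along $g_m$, and maps to $U_{e,m}$. We claim that
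$g_m^!\delta=0$ on $Y$.

If $e<|d|$, then (A3) expresses $g_m^!A_d$ on $Y$ through terms of $A$ of lower degree. The
claim follows from the induction on $|d|$.

If $e=|d|$, then $m=1$, and $g_1^!\delta=A_0\cdot_X(\delta|_{Z_e})$. The class
$\delta|_{Z_e}$ is pushed forward from the locus $X\times\Aff^1$ of constant maps
multiplied by $(z-a)^e$. By homotopy invariance it comes from some
$\sigma\in K(X)[q^{\pm1}]$. Then $\ch_q(\delta)=\sigma/(1-q)$, so $\sigma=J_d-J'_d$. By (A4)
this Laurent polynomial is a proper fraction, so $\sigma=0$. The claim is proved.

{\em Conclusion.} The base change of $\iota$ to $Y$ is the embedding of
$[V\times\Aff^m/\Gamma_m]$, where $\Aff^m$ records the positions of the base points on the
tails. On this stack, $g_m^!\gamma$ is the pull-back of $\gamma_0$, again by homotopy
invariance.

The map $Y\to[V/\Gamma_m]$ is affine. The diagonal subgroup $\Gm\subset\Gamma_m$ is central,
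and acts with positive weights on the generators of the relative coordinate ring. We can
therefore push classes forward along this map, weight by weight. Applied to the relation
$\iota_*g_m^!\gamma=g_m^!\delta=0$, this gives
\[ \gamma_0\cdot[\cO(\Aff^m)]=\gamma_0\cdot(1+\text{terms of positive weight})=0. \]
The term of lowest weight shows that $\gamma_0=0$. By Lemma 5, $\gamma=0$. $\square$

\medskip

{\bf 5. Proof of the WDVV-identity.}
We return to an arbitrary base $S$ and to the series $A$ of Proposition 1. Let
$\ct:\fM_{n+4}\to\overline{\mathcal M}_{0,4}=\PP^1_S$ be the cross-ratio of the first four
markings. The structure sheaves of the three boundary sections of $\PP^1_S$ have the same
class $\theta=1-[\cO(-1)]$. Hence
\[ W_{n,d}=\ev_*\bigl(A_d|_{\cQ_{n+4}}\otimes\ct^*\theta\bigr)\in K(X^{n+4}) \]
is symmetric in the first four factors.

We compute it with the section $12|34$, following \cite{G}. Suppose that exactly $k$ nodes
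of a curve separate the markings $1,2$ from $3,4$. Near this curve, the preimage of the
section has the equation $s_1\cdots s_k=0$, where the $s_i$ are the smoothing parameters of
these nodes. They form part of a system of coordinates over $S$. So the structure sheaf of
the preimage is resolved by those of the intersections of the hypersurfaces $s_i=0$.

The separating nodes are linearly ordered, so these resolutions glue. Their $j$-th term is
the direct image of $\cO$ under the gluing maps
\[ \fM_{n_0+3}\times\fM_{n_1+2}\times\dots\times\fM_{n_{j-1}+2}\times\fM_{n_j+3}
   \to\fM_{n+4},\qquad j\geq1, \]
taken over all distributions of the last $n$ markings. It enters $\ct^*\theta$ with the sign
$(-1)^{j-1}$.

A glued quasimap is stable if and only if its pieces are. The projection formula and (A2)
thus turn the $j$-th term into a convolution of $j+1$ classes $\Omega$. Every
$\Omega_{n_i+2,d_i}$ except $\Omega_{2,0}$ can occur in the middle. Insert $t$ at the last $n$
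markings and sum with the weights $Q^d/n!$. The generating series of the $W_{n,d}$ is then
\[ \sum_{j\geq1}(-1)^{j-1}\,G_3\circ(G_2-[\cO_\Delta])^{\circ(j-1)}\circ G_3
   =G_3\circ G_2^{-1}\circ G_3 . \]
So this kernel on $X^4$ is totally symmetric.

\medskip

{\bf 6. The string equation.}
For stable maps, the map forgetting a marking is the universal curve. This is false for
quasimaps, since a marking may not be a base point. Condition (A4) makes up for the
difference, in every characteristic.

Let $\fL=\fQ_0\times_{\fM_0}\fM_1$ be the stack of quasimaps with a smooth point $y$ which is
allowed to be a base point. Let $\fL^+$ be the stack of objects $(C',y',L',u')$ of $\fQ_1$
together with a modification $\rho:C'\to C$ of an unmarked curve, such that each contracted
component has positive degree and exactly two special points. The contracted locus is then
either empty or a chain with $y'$ on its last component. By Lemma 1(d), $\fL^+$ is \'etale over
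$\fQ_1$, and so it carries the class $A$. Lemma 2 gives a map $\lambda:\fL^+\to\fL$, with
$y=\rho(y')$. It is an isomorphism where $y$ is not a base point.

Let $\pi:\cC_n\to\cQ_n$ be the universal curve. As usual, it parametrizes quasimaps with an
extra smooth point $y$, a constant component being inserted when $y$ meets a special point. In
this way $\cC_n$ is open in $\fQ_0\times_{\fM_0}\fM_{n+1}$, and is smooth over $\fL$. As $n$
varies, these maps cover $\fL$. Except in degree $0$ with $n=2$, we have
\[ \cC_n\times_{\fL}\fL^+=\cQ_{n+1}. \]
Indeed, the left side is \'etale over the right, and on geometric points the inverse contracts
the maximal tail whose only marking is the last one, if there is such a tail. By Lemma 4,
$\lambda$ is proper and tame.

\medskip

{\bf Proposition 4.} {\em We have $\lambda_*A=A$ on $\fL$.}

\medskip

{\em Proof.} Put $\delta=\lambda_*A-A$. Let $\fL_e$ be the open substack where $u$ vanishes at $y$
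to order at most $e$. Then $\delta=0$ on $\fL_0$. Assume that $\delta=0$ on $\fL_{e-1}$.
Multiplication by the equation of $e\,y$ is a map $\iota:\fQ_1\to\fL_e$ with image
$\fL_e\setminus\fL_{e-1}$. It is a closed embedding in any characteristic, since it identifies
$\fQ_1$ with the zero locus of the $(e-1)$-jet of $u$ at $y$. So $\delta=\iota_*\gamma$ on $\fL_e$.

First pull back by the smooth map $[Z_e/\Gm]\to\fL_e$ given by $y=0$. Let $|d|=e$. The class
$\delta_d|_{Z_e}$ is pushed forward from the copy of $X$ formed by constant maps multiplied by
$z^e$. It is therefore determined by the Laurent polynomial
\[ \ch_q(\delta_d)=\ch_q(\lambda_*A_d)-J_d/(1-q). \]
The stack $Z_e^+=Z_e\times_\fL\fL^+$ parametrizes two-pointed quasimaps on chains, stable except
possibly on the first component, with a non-zero tangent vector at the first marking. As in
Proposition 2, it is the total space of $\ell^{-1}$ over the degree $e$ part of $\cQ_2$, where
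$\ell$ is the cotangent line at the first marking. By (A1) and (A2), the class $A$ on $Z_e^+$
restricts on the zero section to $A|_{\cQ_2}$. By homotopy invariance it is the pull-back of that
class. Hence
\[ \ch_q(\lambda_*A_d)=(\ev_1)_*\bigl(A_d|_{\cQ_2}/(1-q\ell)\bigr). \]
By Lemma 6 and (A4), $\ch_q(\delta_d)$ is a proper fraction. So $\delta|_{Z_e}=0$.

Next take the open part $Y=\fQ_1\times_X[Z_e/\Gm]$ of the base change of $\fL_e$ along $b_1$. The
corresponding part of the base change of $\fL^+$ is $\fQ_1\times_X[Z^+_e/\Gm]$. The map $\rho$ is an
isomorphism near the new node, so $C$ and $C'$ have the same smoothing parameter there. Thus (A2)
applies on both stacks, and gives $b_1^!\delta=A\cdot_X(\delta|_{Z_e})=0$ on $Y$.

On the other hand, $b_1^!\delta$ is the push-forward of $\gamma_0$ along the section
$[\fQ_1/\Gm]\to Y$ defined by $z^e$. Projecting back weight by weight, we get $\gamma_0=0$. By
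Lemma 5, $\gamma=0$. $\square$

\medskip

The class $A$ on $\cC_n$ equals $\pi^*A$. To see this, note that the two classes are given by the
construction of Proposition 1 for two families of curves, with and without the inserted
component. Both families are defined over the universal curve of $\fM_n$, which is flat over $\ZZ$.
The contraction between them is an isomorphism near the base points. So it identifies the
modifications, their closures $\fY$ by Lemma 1(a), and the light points with their sheaves. It also
identifies the derived structures, since $f$ is constant on the inserted component.

Finally, $R\pi_*\cO=\cO$. The map $\pi\circ\lambda:\cQ_{n+1}\to\cQ_n$ commutes with the first $n$
evaluations, and we have shown that
\begin{equation}\label{string}
 (\pi\circ\lambda)_*A_d=A_d\qquad\text{for }(n,d)\neq(2,0).
\end{equation}

\medskip

{\bf 7. Formulation and consequences.}
We can now collect the results.

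\medskip

{\bf Theorem.} {\em Let $X$ be smooth and projective over a regular noetherian ring $R$ of finite
dimension. The symmetric classes $\Omega_{n,d}\in K(X^n)$ have the following properties.

(i) The kernel $G_3\circ G_2^{-1}\circ G_3$ is totally symmetric in the four factors of $X^4$.

(ii) The push-forward of $\Omega_{n+1,d}$ along the projection $X^{n+1}\to X^n$ is $\Omega_{n,d}$.

(iii) The classes commute with pull-back along every homomorphism $R\to R'$ of such rings.

(iv) If $R$ is a field of characteristic $0$ or $p>|d|$, and $(n,d)\neq(2,0)$, then
$\Omega_{n,d}=\ev_*\Ovir_{X_{n,d}}$.}

\medskip

{\em Proof.} Part (i) was proved in Section 5. Part (ii) is (\ref{string}), together with the fact
that $\Omega_{3,0}$ is the class of the small diagonal. Part (iii) follows from Proposition 1. For
(iv), Propositions 1, 2 and 3 identify $A_d$ with the push-forward of $\Ovir$ from $\fK_0$. It
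remains to apply Lemma 4. $\square$

\medskip

For $R=\mathbb C$, parts (i) and (iv) give the theorems of Givental and Lee. The equation takes its
original shape over any field. Let $H$ be the quotient of $K(X)\otimes\QQ$ by the kernel of the
pairing $\langle a,b\rangle=\chi(X;a\otimes b)$. It is finite-dimensional. Choose
$\phi_\alpha\in K(X)$ which form a basis of $H$, and put
\[ G(t,Q)=\sum_{n\geq2}\sum_d\frac{Q^d}{n!}(t,\dots,t)_{n,d}. \]
The term with $(n,d)=(2,0)$ is $\frac12\langle t,t\rangle$. Greek subscripts denote derivatives in
the $t_\alpha$, and $(G^{\alpha\beta})$ is the inverse of $(G_{\alpha\beta})$.

\medskip

{\bf Corollary 1.} {\em For a smooth projective variety over any field, the expression
\[ \sum_{\varepsilon,\varepsilon'}
   G_{\alpha\beta\varepsilon}G^{\varepsilon\varepsilon'}G_{\varepsilon'\gamma\delta} \]
is totally symmetric in $\alpha,\beta,\gamma,\delta$. The product
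$\phi_\alpha\bullet\phi_\beta=\sum G_{\alpha\beta\varepsilon}G^{\varepsilon\gamma}\phi_\gamma$ is
commutative and associative, with unit $1=[\cO_X]$. The metric $(G_{\alpha\beta})$ is flat, and so
are the connections $(1-q)\,\mathrm d-\sum(\phi_\alpha\bullet)\,\mathrm dt_\alpha$ for $q\neq1$.}

\medskip

{\em Proof.} An operator defined by a kernel has an adjoint with respect to the pairing, so it
descends to $H$. We have $G_{\alpha\beta}=\langle G_2\phi_\alpha,\phi_\beta\rangle$ and
$G_{\alpha\beta\gamma}=\langle G_3(\phi_\alpha,\phi_\beta),\phi_\gamma\rangle$. The expression is
therefore the value of the kernel in (i) on
$\phi_\alpha\boxtimes\phi_\beta\boxtimes\phi_\gamma\boxtimes\phi_\delta$. Its symmetry gives
associativity, and (ii) gives the unit. The two flatness statements are derived in
\cite[Section 4]{G} by formal computations which use only this symmetry and the existence of the
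potential $G$. $\square$

\medskip

{\bf Corollary 2.} {\em Let $X\to T$ be smooth and projective, with $T$ any connected noetherian
scheme, and let the $P_i$ and the vector bundles $\phi_1,\dots,\phi_n$ be defined on $X$. Then the
integers $(\phi_1,\dots,\phi_n)_{n,d}$ are the same for all fibers, whatever their characteristics.}

\medskip

{\em Proof.} Any two points of $T$ are joined by a chain of specializations and generizations, and
each specialization is dominated by a discrete valuation ring. Apply (iii) and the constancy of the
Euler characteristic of a perfect complex. $\square$

\medskip

In particular, if a variety and the bundles on it lift to characteristic zero, then its correlators
in {\em all} degrees are the Givental--Lee invariants of the lift. For example, the quantum K-ring
of a split flag variety is the same over every field.

\medskip

{\bf 8. Some open questions.}

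{\em (a) Characterization.} When $p\leq|d|$ and $X$ does not lift, our classes are given by a
construction, and we have no axioms which single them out. The proof of Proposition 3 fails at one
point: the map $x\mapsto e\,x$ from a curve to its $e$-th symmetric power is inseparable when $p$
divides $e$. Is there a replacement for (A3) which accounts for this?

\medskip

{\em (b) Riemann--Roch.} In characteristic zero, Givental and Tonita \cite{GT} express the
K-theoretic invariants of genus $0$ through cohomological ones. We expect their formula to hold for
our classes and the invariants of \cite{P}. It would then impose integrality conditions on the
Gromov--Witten invariants of varieties which do not lift.

\medskip

{\em (c) Higher genus.} We have removed the wild automorphisms which live on rational tails. In
positive genus the stable curves themselves have wild automorphisms, and numerical invariants would
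require a further idea.

\end{document}
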